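# Explicit Streaming Codes That Achieve List-Decoding Capacity at Every Delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the transmission of a stream of messages over a channel that may corrupt packets as well as erase them. A streaming code of rate $R$ can withstand erasures in a fraction $1-R$ of a decoding window, but unique decoding from errors stops at half of that fraction. We show that list decoding closes this gap, with one code serving all delays. For every $R$, $\varepsilon$ and $H$ we construct an explicit linear streaming code of rate at least $R$ whose packets have $\mathrm{poly}(\log H,1/\varepsilon)$ bits. Given the past and any window of at most $H$ packets, of which a fraction $1-R-\varepsilon$ may be arbitrarily corrupted, a deterministic polynomial-time decoder outputs a constant-size list containing the first messages of the window. Consequently, the code is an explicit tree code that is efficiently list decodable up to capacity.

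## I. Introduction

In interactive audio and video, and in control over a network, data must be encoded as it is produced and recovered shortly afterwards. There is often no time for retransmission, and a long block code introduces too much delay. Streaming codes are forward error correction schemes designed for this setting.

Martinian and Sundberg [1] found optimal streaming codes for erasure bursts. Badr et al. [2] considered a sliding-window channel with either a burst or several arbitrary erasures, and its capacity was determined in [3], [4]. Domanovitz, Fong and Khisti [5] gave an explicit capacity-achieving code over a field of size quadratic in the delay; see also [6]. For arbitrary erasures, these results say that rate $R$ is compatible with losing a fraction $1-R$ of every window.

Two assumptions underlie these results. The first is that the destination knows which packets are damaged. Without this knowledge, correcting $N$ errors is as demanding as correcting $2N$ erasures; see Bhatnagar and Kumar [7]. For block codes, the factor of two disappears if the decoder may output a short list. Guruswami and Rudra [8] showed that folded Reed–Solomon codes are efficiently list decodable from a fraction $1-R-\varepsilon$ of errors.

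The second assumption is that the encoder knows the delay. For one prescribed delay, block codes can be interleaved diagonally, but the resulting code does not survive a disturbance longer than its block. Codes that work at all delays simultaneously are the tree codes of Schulman [9], closely related to convolutional codes with a maximum distance profile [10]. Cohen, Haeupler and Schulman [11] constructed tree codes of constant distance and slowly vanishing rate, and Narayanan and Weidner [12] decoded them from a sublinear number of errors. Recently, Dittmer and Ostrovsky [13] and Wang [14] constructed tree codes of constant rate and distance over a constant alphabet, the latter with an efficient decoder. Distance alone, even if optimal, guarantees short lists only up to the Johnson radius $1-\sqrt R$. List-decodable tree codes were introduced by Braverman and Efremenko [15], who proved their existence probabilistically.

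In this paper we remove both assumptions. To our knowledge, ours are the first explicit tree codes that are list decodable up to $1-R-\varepsilon$ in polynomial time. As for folded Reed–Solomon codes, the packet size is not constant; here it is polylogarithmic in the largest delay.

Several ingredients come from earlier work. Block codes on dyadic intervals appear in [16]. Monomial shifts were used for tree codes by Pudlák [17] and Yankovitz [18], and we claim no novelty for shifts as a means of obtaining distance. Peeling a sum of shifted sequences is the idea of zigzag decoding [19]. We also use the interpolation step of Guruswami and Wang [20], the subspace designs of Guruswami and Kopparty [21], a counting argument of Kopparty, Ron-Zewi, Saraf and Wootters [22], and an algorithm of Ivanyos, Qiao and Subrahmanyam [23]. The main new step is a decoder in which block codes at all time scales exchange *subspaces* of candidates, together with a rank inequality that keeps these subspaces small however long the exchange continues.

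The remainder of this section gives the model and the results. Section II describes the code. Section III proves the main theorem, Section IV derives the tree-code statement and the converse, and Section V concludes.

### A. Notation

All subspaces and dimensions are over a finite field $\mathbb F$ of characteristic two. We write $\mathbb A=\mathbb F[u^{\pm1},z^{\pm1}]$ for the Laurent polynomials in $u$ and $z$, and $[u^d]Z$ for the coefficient of $u^d$ in $Z$. For a sequence $\mathbf s$, we write $\mathbf s_{\le t}$ for its prefix ending at time $t$.

### B. Streaming Codes

**Definition 1.** A *streaming code* maps messages $\mathbf s_0,\mathbf s_1,\ldots$ of $k_b$ bits each to packets $\mathbf x_t=f_t(\mathbf s_0,\ldots,\mathbf s_t)$ of $n_b$ bits each. Its rate is $k_b/n_b$. It is *linear* if every $f_t$ is linear.

### C. Channel Model

The destination receives $\mathbf y_t$ at time $t$. The channel knows the code and the entire message sequence, and may replace packets arbitrarily. An erased packet is read as zero, so erasures are a special case of errors.

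**Definition 2.** A message sequence *agrees* with $\mathbf y$ at time $t$ if its encoding satisfies $\mathbf x_t=\mathbf y_t$. A *$(T,N)$-error channel* alters at most $N$ of any $T+1$ consecutive packets.

The corresponding erasure channel has capacity $(T-N+1)/(T+1)$ at delay $T$ [2].

### D. Main Result

Fix $0<R<R+\varepsilon\le1$ and an integer $H\ge2$, and put
$$\delta=\frac1{\lceil 10/\varepsilon\rceil},\qquad L=(2/\delta^3)^{2/\delta^2}.$$

**Theorem 1.** *There is a linear streaming code of rate at least $R$, with packets of $\mathrm{poly}(\log H,1/\varepsilon)$ bits, and a deterministic decoder with the following property.*

*The decoder is given any $t_0\ge0$, any $1\le\ell\le H$, any past $\mathbf s_0,\ldots,\mathbf s_{t_0-1}$, and any packets $\mathbf y_{t_0},\ldots,\mathbf y_{t_0+\ell-1}$. It outputs a list of size at most $L$ that contains*
$$(\mathbf s_{t_0},\ldots,\mathbf s_{t_0+\lfloor\delta\ell\rfloor})$$
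*for every continuation of the past that agrees with at least $(R+\varepsilon)\ell$ of these packets.*

*Constructing the code and encoding a packet take time $\mathrm{poly}(H/\varepsilon)$. Decoding takes time $(H/\varepsilon)^{O(1/\varepsilon^2)}$.*

The destination need not actually know the past. Let $\mathcal L_t(\mathbf y)$ be the set of sequences $(\mathbf s_0,\ldots,\mathbf s_t)$ that agree with $\mathbf y$ in at least a fraction $R+\varepsilon$ of every interval $[t',t]$, $0\le t'\le t$. This is the usual suffix notion of closeness for tree codes.

**Theorem 2.** *Fix $\varepsilon$ and use the code of Theorem 1. For every $\mathbf y$ and $t<H$, the set $\mathcal L_t(\mathbf y)$ has at most $L(t+1)^{(\ln L)/\delta}$ elements and can be computed deterministically in time $\mathrm{poly}(H)$.*

*In particular, suppose that $i+T<H$ and $N\le(1-R-\varepsilon)(T+1)$. Over any $(T,N)$-error channel, a polynomial-size list containing $(\mathbf s_0,\ldots,\mathbf s_i)$ can be computed in polynomial time from $\mathbf y_0,\ldots,\mathbf y_{i+T}$.*

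The encoder depends on neither $T$ nor $N$. The error fraction is optimal up to $\varepsilon$, even among codes designed for a single delay.

**Proposition 1.** *Suppose that, over every $(T,N)$-error channel and for every $t$, the messages before time $t$ and the packets $\mathbf y_t,\ldots,\mathbf y_{t+T}$ determine a list of size at most $L'$ containing $\mathbf s_t$. Then*
$$\frac{k_b}{n_b}\le\frac{T-N+1}{T+1}+\frac{\log_2L'}{n_b}.$$

## II. Explicit Construction of the Streaming Code

We first recall two tools. We then define the encoder and record its properties.

### A. Folded Reed–Solomon Codes and Shrunk Subspaces

Number a set of positions $0,\ldots,N_0-1$, and let $\gamma\in\mathbb F$ have multiplicative order at least $mN_0$. The *folded value* of a polynomial $P(X)$ at position $p$ is
$$P\langle p\rangle=\big(P(\gamma^{pm}),P(\gamma^{pm+1}),\ldots,P(\gamma^{pm+m-1})\big).$$

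**Lemma 1 ([21]).** *Let $c\le N_0$, and let $V\subseteq\mathbb F[X]$ be a space of polynomials of degree less than $mc$, with $\dim V=r\le m/2$. Then*
$$\sum_p\dim\{P\in V:P\langle p\rangle=0\}\le rc\,(1+2r/m).$$

**Lemma 2 (consequence of [23]).** *Given finitely many linear maps $g_{a,p}:X_a\to Z_p$ and a positive integer $\alpha$, one can find subspaces $U_a\subseteq X_a$ maximizing*
$$\alpha\sum_a\dim U_a-\sum_p\dim\Big(\sum_a g_{a,p}(U_a)\Big)$$
*deterministically, in time polynomial in $\alpha$ and the input size.*

Both lemmas are derived in Appendix A.

### B. The Encoder

Define
$$K=\lfloor\log_2H\rfloor+1,\qquad M=100K/\delta,\qquad \rho=M^{12},$$
$$n=M^{39},\qquad k=\lceil(R+\delta)n\rceil,\qquad m=M^{90}.$$
Thus $R+\delta\le k/n\le R+2\delta$. Let $|\mathbb F|$ be the least power of two exceeding $4nmH$, and let $\gamma$ generate $\mathbb F^*$. The code is built in four steps.

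**1) Positions.** Each time $t$ has $k$ *source positions*, with coordinates $\tau(p)=t+j/k$ for $0\le j<k$. It also has $n$ separate *channel positions*, with coordinates $\tau(p)=t+j/n$ for $0\le j<n$. We write $t(p)$ for the time of $p$.

The message $\mathbf s_t$ consists of one symbol $s[p]\in\mathbb A^m$ for each source position of time $t$. In these symbols the exponents of $u$ lie in $[0,M^4)$ and those of $z$ lie in $[0,M^{40})$.

**2) Cells.** For $0\le h<K$ and $a\ge0$, the *cell* $J=(h,a)$ has level $h$ and size $|J|=2^h$. It contains the source positions of the times $t$ with
$$a2^h\le t<(a+1)2^h,$$
and the channel positions of the times $t$ with
$$(a+2)2^h\le t+2<(a+5)2^h.$$
Each cell numbers its at most $4n|J|$ positions consecutively. Folded values of polynomials associated with $J$ refer to this numbering.

**3) Shifts.** The *slope* of $J$ is $\kappa_J=(3+(a\bmod3))/2^h$. For $p\in J$ and an integer $b\ge1$, put
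$$\omega^{(b)}_J(p)=\big\lfloor b\,\kappa_J\,(\tau(p)-a2^h)\big\rfloor\in[0,25b).$$
We use the coarse shift $v_J=\omega_J^{(M^3)}$ and the fine shift $w_J=\omega_J^{(M^{39})}$.

**4) Encoding.** Let $P_J\in\mathbb A[X]$ be the unique polynomial of degree less than $mk|J|$ such that
$$s[p]=u^{v_J(p)}z^{w_J(p)}P_J\langle p\rangle\qquad\text{for every source position }p\in J. \tag{1}$$
It is obtained by Lagrange interpolation. The packet $\mathbf x_t$ consists of the symbols
$$x[p]=\sum_{J\ni p}u^{v_J(p)}z^{w_J(p)}P_J\langle p\rangle \tag{2}$$
at the channel positions $p$ of time $t$.

In (2) the exponents of $u$ range over at most $M^4(1+50/M)$ values, and those of $z$ over at most $M^{40}(1+50/M)$ values. The rate is therefore at least
$$(k/n)(1+50/M)^{-2}\ge(k/n)(1-\delta)\ge R.$$
A packet has $O(M^{173}\log|\mathbb F|)=O(M^{174})$ bits. The encoder is linear, has memory less than $5H$, and runs in time $\mathrm{poly}(H/\varepsilon)$.

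Fix a window of $\ell\le H$ consecutive times. Call a cell *relevant* if it has both a source time and a channel time in the window.

**Property 1.**

(a) Every channel time of $J$ exceeds every source time of $J$ by at least $|J|-1$. In particular, the encoder is causal.

(b) If $t'\le t$ lie in the window, some relevant cell has $t'$ as a source time and $t$ as a channel time.

(c) A source position lies in $K$ cells, and a channel position in at most $3K$ cells.

(d) The relevant cells satisfy $\sum_J|J|\le2K\ell$.

*Proof.* Parts (a) and (c) follow from the definition. For (b), choose $h$ with $2^{h+1}\le t-t'+2<2^{h+2}$, and take the cell of level $h$ having $t'$ as a source time. For (d), part (a) shows that a relevant cell has size at most $\ell$ and that its last source time lies in the window. The source intervals of the relevant cells of one level are thus disjoint subsets of an interval of length $2\ell$. ∎

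**Property 2.** Let $b\le n$, and attach a set $E_J$ of at most $r$ integers to every relevant cell. Call $p$ a *tie* if it lies in two distinct relevant cells $J,J'$ and
$$e+\omega^{(b)}_J(p)=e'+\omega^{(b)}_{J'}(p)\qquad\text{for some }e\in E_J,\ e'\in E_{J'}.$$
Then there are at most $140K^2r^2n\ell/b$ ties.

The reason is that overlapping cells have different slopes. The calculation is in Appendix B.

### C. Example

For $H\ge4$, the packet $\mathbf x_{12}$ is a sum over the following eight cells.

| Level | Source times | Slopes |
|---|---|---|
| 0 | $\{10\},\ \{11\},\ \{12\}$ | $4,\ 5,\ 3$ |
| 1 | $[6,7],\ [8,9],\ [10,11]$ | $3/2,\ 2,\ 5/2$ |
| 2 | $[0,3],\ [4,7]$ | $3/4,\ 1$ |

The two shifts have different purposes. Suppose that a correctly received symbol is $u^2A+u^5B$, where $A$ and $B$ come from two cells. Its $u^8$-coefficient is $[u^6]A+[u^3]B$. If $[u^6]A$ is known to lie in a small subspace, then so is $[u^3]B$. Enough such observations allow the second cell to be decoded one coefficient further. Thus the shifts in $u$ let information pass between cells. The shifts in $z$ ensure that the subspaces produced in this way stay small.

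## III. Proof of Theorem 1

By linearity, we subtract the contribution of the given past and assume that all messages before the window are zero. We relabel the times of the window as $0,\ldots,\ell-1$, leaving the cells unchanged.

From now on only relevant cells are considered, since the others contribute zero to the window. We discard channel positions outside the window. We keep all $k|J|$ source positions of each cell, including those before the window.

A *target* is a sequence that agrees with $\mathbf y$ at least $(R+\varepsilon)\ell$ times. The *head* of a sequence is its prefix ending at time $\lfloor\delta\ell\rfloor$. Its *surplus* at time $t$ is
$$S(t)=\sum_{t'=0}^{t}\Big(\mathbf 1\{\mathbf x_{t'}=\mathbf y_{t'}\}-\frac kn-\delta\Big),\qquad S(-1)=0.$$
Each summand is less than one.

The decoder has two stages. The first places a prefix of every target in a space of dimension at most $\rho$. The second reduces the dimension to a constant. Both rest on the following inequality.

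### A. A Rank Inequality

**Lemma 3.** *For each cell $J$, let $V_J\subseteq\mathbb A[X]$ be a space of dimension at most $\rho$ of polynomials of degree less than $mk|J|$. For $p\in J$, let*
$$\psi_{J,p}(P)=u^{d(J,p)}z^{w_J(p)}P\langle p\rangle,$$
*where the integers $d(J,p)$ are arbitrary. Then*
$$\sum_p\Big(\sum_{J\ni p}\dim V_J-\dim\sum_{J\ni p}\psi_{J,p}(V_J)\Big)\le k\sum_J|J|\dim V_J+\delta n\ell. \tag{3}$$

*Proof.* Order the monomials $z^eu^d$ lexicographically by $(e,d)$. For a monomial $\mu$, let $V_J^\mu\subseteq\mathbb F[X]$ be the space of $\mu$-coefficients of those members of $V_J$ that involve no smaller monomial. Then $\sum_\mu\dim V_J^\mu=\dim V_J$. Write
$$\eta_p(V)=\dim\{P\in V:P\langle p\rangle=0\}.$$
Let $E_J$ consist of the $z$-exponents of the monomials $\mu$ with $V_J^\mu\ne0$, and define ties with respect to the fine shift.

Suppose that $p$ is not a tie. For each $J\ni p$ and each $\mu$, choose $\dim V_J^\mu-\eta_p(V_J^\mu)$ members of $V_J$ whose smallest monomial is $\mu$ and whose $\mu$-coefficients have independent folded values at $p$. Their images under $\psi_{J,p}$ have smallest monomial $\mu u^{d(J,p)}z^{w_J(p)}$, with independent coefficients. These monomials are distinct for distinct pairs $(J,\mu)$, so all the chosen images are independent. Hence the term of (3) at $p$ is at most $\sum_{J\ni p}\sum_\mu\eta_p(V_J^\mu)$.

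By Lemma 1 and Property 1(d), the positions that are not ties contribute at most
$$k\sum_J|J|\dim V_J+4K\rho^2n\ell/m.$$
Each tie contributes at most $3K\rho$. By Property 2, the ties contribute at most
$$420K^3\rho^3n\ell/M^{39}=420K^3n\ell/M^3.$$
Each of the two error terms is at most $\delta n\ell/2$. ∎

With a single cell there are no ties. The same argument therefore shows that
$$\sum_{p\in J}\eta_p(V)\le rk|J|(1+2r/m) \tag{4}$$
for every space $V\subseteq\mathbb A[X]$ of dimension $r\le m/2$ whose members have degree less than $mk|J|$.

**Definition 3.** A *tower* is a sequence $U=(U_0,\ldots,U_{\ell-1})$, where $U_t$ is a linear space of prefixes ending at time $t$, and truncation maps $U_{t+1}$ into $U_t$.

Let $C_p$ be the linear map that sends a message prefix to the channel symbol $x[p]$.

**Lemma 4.** *If $U$ is a tower with $\dim U_t\le\rho$ for all $t$, then*
$$\sum_{p\ \mathrm{channel}}\dim\ker\big(C_p|_{U_{t(p)}}\big)\le k\sum_t\dim U_t+\delta n\ell.$$

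*Proof.* Let $V_J$ be the space of polynomials $P_J$ that (1) assigns to the members of $U_t$, where $t$ is the last source time of $J$. Apply Lemma 3 with $d(J,p)=v_J(p)$.

For a channel position $p$, the map $\mathbf s\mapsto(P_J)_{J\ni p}$ sends $U_{t(p)}$ into $\bigoplus_{J\ni p}V_J$. It is injective by Property 1(b). By (2), the term of (3) at $p$ is therefore at least $\dim\ker(C_p|_{U_{t(p)}})$.

For a source position $p$ in the window, (1) shows that every $\psi_{J,p}(V_J)$ lies in $\{s[p]:\mathbf s\in U_{t(p)}\}$. Before the window these images are zero. The source positions thus contribute at least
$$k\sum_J|J|\dim V_J-k\sum_t\dim U_t$$
to the left side of (3). Rearranging gives the claim. ∎

### B. The First Stage

Let $\mathcal P_J$ be the space of polynomials in $X$ of degree less than $mk|J|$, with coefficients in $\mathbb F[z^{\pm1}]$ whose exponents lie in $(-25M^{39},M^{40})$. Put
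$$\varphi_{J,p}(P)=z^{w_J(p)}P\langle p\rangle.$$
For any message sequence, $P_{J,d}:=[u^d]P_J$ belongs to $\mathcal P_J$. Equations (1) and (2) become
$$[u^\lambda]s[p]=\varphi_{J,p}\big(P_{J,\lambda-v_J(p)}\big)\qquad\text{for each }J\ni p, \tag{5}$$
$$[u^\lambda]x[p]=\sum_{J\ni p}\varphi_{J,p}\big(P_{J,\lambda-v_J(p)}\big). \tag{6}$$

For a channel position, let $Y_p^0$ be the span of the coefficients $[u^\lambda]y[p]$ of the received symbol, so that $\dim Y_p^0\le2M^4$. For a source position, let $Y_p^0=0$. The decoder maintains spaces $V_J\subseteq\mathcal P_J$, initially zero, and the spaces
$$Y_p=Y_p^0+\sum_{J\ni p}\varphi_{J,p}(V_J).$$
A position is *live* if $\dim Y_p\le M^6$, and *dead* otherwise. Put
$$\theta_J=(k+n/M)|J|.$$
Call $P\in\mathcal P_J$ *supported* if $\varphi_{J,p}(P)\in Y_p$ at more than $\theta_J$ live positions of $J$.

**Lemma 5.** *One can compute in polynomial time a space $\mathcal Q_J\subseteq\mathcal P_J$ of dimension at most $2M^{88}$ that contains all supported polynomials.*

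*Proof.* We follow the interpolation method of [20]. For a live position $p$, let $\bar Y_p\subseteq\mathbb F^m$ be spanned by all $z$-coefficients of members of $Y_p$. Fewer than $2M^{40}$ exponents occur, so $\dim\bar Y_p\le2M^{46}$.

Put $g=M^{48}$ and $\Delta=mn|J|/(2M)$. Find $A_0,\ldots,A_{g-1}\in\mathbb F[X]$, not all zero and of degree less than $\Delta$, such that
$$\sum_{a=0}^{g-1}A_a(\gamma^{pm+j})\,\xi_{j+a}=0$$
for every live $p\in J$, every $\xi\in\bar Y_p$ and every $0\le j\le m-g$. There are $M^{47}mn|J|/2$ unknowns and at most $8M^{46}mn|J|$ independent homogeneous equations, so a solution exists.

Let $Q\in\mathbb F[X]$ be a $z$-coefficient of a supported polynomial. Then $\sum_aA_a(X)Q(\gamma^aX)$ has degree less than $mk|J|+\Delta$. It has more than $\theta_J(m-g)\ge mk|J|+\Delta$ roots, and hence is zero.

This is a linear condition on $Q$. Comparing top coefficients shows that, for every nonzero solution, $\gamma^{\deg Q}$ is a root of a fixed nonzero polynomial of degree less than $g$. The solutions of degree less than $mk|J|$ thus have fewer than $g$ different degrees, so they form a space of dimension less than $g$. Let $\mathcal Q_J$ consist of the members of $\mathcal P_J$ all of whose $z$-coefficients are solutions. ∎

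**Update rule.** Let $J$ have $N_J>\theta_J$ live positions. Every member of $V_J$ is then supported, so $V_J\subseteq\mathcal Q_J$. For $V_J\subseteq V\subseteq\mathcal Q_J$, write
$$r_p(V)=\dim\big(Y_p+\varphi_{J,p}(V)\big)-\dim Y_p.$$
Apply Lemma 2 to the maps induced by $\varphi_{J,p}$ on $\mathcal Q_J/V_J$, with values taken modulo $Y_p$. This finds a space $V$ maximizing
$$(N_J-\theta_J)(\dim V-\dim V_J)-\sum_{p\in J\ \mathrm{live}}r_p(V). \tag{7}$$
If the maximum is positive, replace $V_J$ by $V$. Repeat until no cell can be updated.

A supported polynomial $P\notin V_J$ would make (7) positive for $V=V_J+\mathbb FP$. Therefore, at termination,
$$V_J\text{ contains every supported polynomial of }J. \tag{8}$$

**Lemma 6.** *Throughout the process, $\dim V_J\le8M^7$ for every cell, and at most $13n\ell/M$ positions are dead. In particular, the process ends in polynomial time.*

*Proof.* Consider an update to a space $V$ of dimension $r$. Since (7) is positive and $N_J>\theta_J$,
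$$\theta_Jr<\sum_{p\in J\ \mathrm{live}}\big(r-r_p(V)\big).$$
The summand is the dimension of $\{P\in V:\varphi_{J,p}(P)\in Y_p\}$, which is at most $\eta_p(V)+M^6$. As $r\le2M^{88}$, inequality (4) gives
$$\Big(k+\frac nM\Big)|J|\,r<\Big(k+\frac n{2M}\Big)|J|\,r+4n|J|M^6.$$
Hence $r\le8M^7$.

To count the dead positions, consider
$$D=\sum_p\Big(\dim Y_p^0+\sum_{J\ni p}\dim V_J-\dim Y_p\Big),$$
which is initially zero. An update that raises $\dim V_J$ by $e$ raises $D$ by $\sum_{p\in J}(e-r_p(V))$. All these summands are nonnegative, and by (7) the live ones sum to more than $\theta_Je$. Thus
$$D\ge\sum_J\theta_J\dim V_J.$$
On the other hand, $8M^7\le\rho$, so Lemma 3 gives
$$D\le2M^4n\ell+k\sum_J|J|\dim V_J+\delta n\ell.$$
The terms involving $k$ cancel, and we obtain $\sum_J|J|\dim V_J\le3M^5\ell$. Consequently,
$$\sum_p\dim Y_p\le2M^4n\ell+4n\sum_J|J|\dim V_J\le13M^5n\ell.$$
Every dead position contributes more than $M^6$ to this sum. ∎

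After termination, let $\mathcal X_t$ be the space of prefixes ending at time $t$ such that $P_{J,d}\in V_J$ for every $d$ and every cell $J$ having $t$ as a channel time. It is computed by linear algebra. By Property 1(b) these polynomials determine the prefix, so
$$\dim\mathcal X_t\le3K\cdot2M^4\cdot8M^7\le\rho.$$

**Lemma 7.** *For every target there is a time $t^*$ with $\mathbf s_{\le t^*}\in\mathcal X_{t^*}$ and $S(t^*)\ge6\delta\ell$.*

*Proof.* Fix a target. Call $J$ *open* if $P_{J,d}\notin V_J$ for some $d$, and let $\nu_J$ be the least such $d$. Let $t^*$ be the last time in the window that is not a channel time of an open cell, or $-1$ if there is none. If $t^*\ge0$, then $\mathbf s_{\le t^*}\in\mathcal X_{t^*}$.

Call a position *exceptional* if it is dead, or if two open cells containing it have the same value of $\nu_J+v_J(p)$. By Lemma 6 and Property 2, the number of exceptional positions is at most
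$$13n\ell/M+140K^2n\ell/M^3\le14n\ell/M.$$

Say that $p$ *supports* an open cell $J\ni p$ if $p$ is live and $\varphi_{J,p}(P_{J,\nu_J})\in Y_p$. By (8), at most $\theta_J$ positions support $J$. We count supports at the non-exceptional positions.

- *A channel position at a time of agreement after $t^*$.* It lies in an open cell. Choose the open cell $J\ni p$ with the smallest value $\lambda=\nu_J+v_J(p)$. In (6), the left side lies in $Y_p^0$, and the term of every other cell $J'$ lies in $\varphi_{J',p}(V_{J'})$. So $p$ supports $J$.

- *A source position at a time at most $t^*$.* If it precedes the window, its symbol is zero. Otherwise, by Property 1(b), it lies in a cell that is not open. In both cases all coefficients $[u^\lambda]s[p]$ lie in $Y_p$. By (5), $p$ supports every open cell containing it.

- *A source position at a time after $t^*$.* If it lies in any open cell, let $J'$ be the one with the largest value of $\nu_{J'}+v_{J'}(p)$. By (5), $[u^\lambda]s[p]\in Y_p$ for all smaller $\lambda$. So $p$ supports every open cell containing it, except possibly $J'$.

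Let $G$ be the number of agreements after $t^*$. An exceptional position removes at most $K$ supports from this count. Hence
$$nG+k\sum_{J\ \mathrm{open}}|J|-k(\ell-1-t^*)-\frac{14Kn\ell}M\le\sum_{J\ \mathrm{open}}\theta_J.$$
By Property 1(d) and $16K/M\le\delta$, this gives
$$G\le\frac kn(\ell-1-t^*)+\delta\ell.$$
The target has at least $(R+\varepsilon)\ell$ agreements in total. Therefore
$$S(t^*)\ge(R+\varepsilon-k/n-2\delta)\ell\ge6\delta\ell.$$
In particular, $t^*\ge0$. ∎

### C. The Second Stage

For a channel position $p$, let $\bar C_p$ be the map $C_p$ followed by reduction modulo $\mathbb F\,y[p]$. It annihilates every prefix that agrees with $\mathbf y$ at time $t(p)$. Let $\alpha=n-k-\delta n$, a positive integer. For a tower $U$, define
$$\Gamma(U)=\alpha\sum_t\dim U_t-\sum_{p\ \mathrm{channel}}\dim\bar C_p(U_{t(p)}).$$
A prefix ending at time $t$ is a *record* if $S(t)>S(t')$ for all $-1\le t'<t$. To *adjoin* a prefix to a tower means to add it, and all its truncations, to the corresponding spaces.

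**Lemma 8.**

*(a) Adjoining a record that is not already in a tower strictly increases $\Gamma$.*

*(b) If $\Gamma(U)\ge0$ and $\dim U_t\le\rho$ for all $t$, then $\sum_t\dim U_t\le2\ell/\delta$.*

*Proof.* (a) Let the record end at time $t$, and let $t_1$ be the first time at which its truncation is not in the tower. Exactly the spaces $U_{t_1},\ldots,U_t$ grow, each by one dimension. The second sum in $\Gamma$ grows by at most $n$ at each time of disagreement in $[t_1,t]$, and does not grow elsewhere. Thus $\Gamma$ grows by at least $n(S(t)-S(t_1-1))>0$.

(b) The assumption $\Gamma(U)\ge0$ says that
$$\sum_p\dim\ker\big(\bar C_p|_{U_{t(p)}}\big)\ge(k+\delta n)\sum_t\dim U_t.$$
Passing from $C_p$ to $\bar C_p$ enlarges a kernel by at most one dimension. By Lemma 4, the left side is at most $k\sum_t\dim U_t+(1+\delta)n\ell$. The claim follows. ∎

Call a prefix *admissible* if its final surplus is at least $4\delta\ell$. Such a prefix is long enough to have a head. For each $t^*\in[0,\ell-1]$, the decoder does the following.

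1. Among the towers whose members are truncations of members of $\mathcal X_{t^*}$, find one maximizing $\Gamma$.
2. For every $t$ with $\dim U_t\le2/\delta^2$, enumerate $U_t$ and output the heads of its admissible members.

Step 1 is an instance of Lemma 2. Take $X_t$ to be the truncation of $\mathcal X_{t^*}$ for $t\le t^*$, and zero afterwards. Take $g_{t,p}=\bar C_p$ if $t(p)\le t$, and zero otherwise. A maximizer is automatically a tower, because adding missing truncations increases the first sum in Lemma 2 and leaves the second unchanged. On towers the objective equals $\Gamma$.

Step 2 examines at most $\ell\,|\mathbb F|^{2/\delta^2}$ prefixes. The total running time is thus $(H/\varepsilon)^{O(1/\varepsilon^2)}$.

We check that the head of every target is output. Take $t^*$ from Lemma 7, and let $t^\circ$ be the first maximizer of $S$ on $[0,t^*]$. Then $\mathbf s_{\le t^\circ}$ is a record with surplus at least $6\delta\ell$. By Lemma 8(a), it belongs to the maximizing tower.

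This tower has $\Gamma\ge0$, since the zero tower is allowed. By Lemma 8(b), one of the more than $\delta\ell$ times $t\in[t^\circ-\lfloor\delta\ell\rfloor,t^\circ]$ has $\dim U_t\le2/\delta^2$. At that time $S(t)\ge5\delta\ell$, so Step 2 outputs the head.

### D. The List Size

It remains to bound the number of distinct outputs.

**Lemma 9.** *The admissible prefixes have at most $L$ distinct heads.*

*Proof.* We first reduce to a single space of constant dimension. Truncate each admissible prefix at the first maximizer $t^\circ$ of its surplus. This gives a record with the same head and surplus at least $4\delta\ell$.

Start from the zero tower. Whenever one of these records has its truncation at time $t^\circ-\lfloor\delta\ell\rfloor$ outside the tower, adjoin the record. Each step keeps $\Gamma\ge0$ and increases $\sum_t\dim U_t$ by more than $\delta\ell$. After $j$ steps all dimensions are at most $j$. Since $2/\delta^2\le\rho$, Lemma 8(b) stops the process after fewer than $2/\delta^2$ steps.

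Extend the adjoined records by zeros to length $\ell$, and let $\mathcal A_0$ be their span. Every admissible prefix now has a truncation of surplus at least $3\delta\ell$ that extends to a member of $\mathcal A_0$. Truncating once more, we may take it to be a record.

For an integer $0\le a\le2/\delta^2$, let $F(a)$ be the largest number of heads of records of surplus at least $3\delta\ell$ that extend to members of one affine space of dimension at most $a$. Clearly $F(0)\le1$. Following the pruning idea of [22], we show that
$$F(a)\le\max\{1,\ (a/\delta)F(a-1)\}. \tag{9}$$

Let $\mathcal A$ be such an affine space, and let $Z$ be its direction space. If every member of $Z$ has zero head, there is at most one head. Otherwise, let $a(t)$ be the dimension of the truncation of $Z$ at time $t$. This function is nondecreasing, at most $a$, and positive from some time $t_1\le\lfloor\delta\ell\rfloor$ onwards. Call $t$ *informative* if the packet $\mathbf x_t$ is not constant on $\mathcal A$.

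Fix one of the records, ending at time $t^\circ$, and let $\mathcal G\subseteq[0,t^\circ]$ be its times of agreement. On $[0,t^\circ]$, write $a(t)=\sum_e\mathbf 1\{t\ge t_e\}$ with $t_1\le t_2\le\cdots\le t^\circ$. Then
$$\sum_{t\in\mathcal G}a(t)-\frac kn\sum_{t\le t^\circ}a(t)\ge\sum_e\big(S(t^\circ)-S(t_e-1)\big)\ge2\delta\ell.$$
Here every term of the middle sum is positive because we have a record, and the first is at least $3\delta\ell-t_1$.

Now apply Lemma 4 to the truncations of $Z$ up to time $t^\circ$, with zero spaces afterwards. It gives
$$\sum_{\substack{t\le t^\circ\\ t\text{ not informative}}}a(t)\le\frac kn\sum_{t\le t^\circ}a(t)+\delta\ell.$$
Comparing the two inequalities shows that $\mathcal G$ contains at least $\delta\ell/a$ informative times.

For an informative time $t$, the condition $\mathbf x_t=\mathbf y_t$ defines an empty set or a proper affine subspace of $\mathcal A$. It therefore accounts for at most $F(a-1)$ heads. There are at most $\ell$ informative times, and every head is counted at least $\delta\ell/a$ times. This proves (9).

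Applying (9) repeatedly, starting from $\mathcal A_0$, gives at most $(2/\delta^3)^{2/\delta^2}=L$ heads. ∎

This completes the proof of Theorem 1.

## IV. Proofs of Theorem 2 and Proposition 1

*Proof of Theorem 2.* Start with the empty past. For each candidate past, apply Theorem 1 to the remaining window ending at time $t$, and extend the candidate by every head returned.

A member of $\mathcal L_t(\mathbf y)$ has sufficient agreement on every such window, so it survives all rounds. In each round the remaining length falls below $1-\delta$ times its previous value, and the number of candidates grows by a factor of at most $L$. There are at most $1+\delta^{-1}\ln(t+1)$ rounds. This gives the bounds on the size and the running time. Testing the final candidates yields $\mathcal L_t(\mathbf y)$ exactly.

For the second assertion, consider the transmitted sequence and put
$$\Sigma(t)=\sum_{t'=0}^{t}\big(\mathbf 1\{\mathbf x_{t'}=\mathbf y_{t'}\}-R-\varepsilon\big).$$
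The channel constraint gives $\Sigma(t+T+1)\ge\Sigma(t)$ for all $t\ge-1$. Hence the maximum of $\Sigma$ on $[-1,i+T]$ is attained at some $t\in[i,i+T]$. For this $t$ we have $\mathbf s_{\le t}\in\mathcal L_t(\mathbf y)$. The decoder outputs the truncations at time $i$ of $\mathcal L_i(\mathbf y),\ldots,\mathcal L_{i+T}(\mathbf y)$. ∎

*Proof of Proposition 1.* We use the periodic-channel argument familiar from erasure converses [2]. Let the channel replace by zero the first $N$ packets of every period of length $T+1$. This is a $(T,N)$-error channel. The untouched packets of the first $j+1$ periods leave at most $(L')^{j(T+1)}$ possibilities for the messages of the first $j$ periods. Thus
$$j(T+1)k_b\le(j+1)(T-N+1)n_b+j(T+1)\log_2L'.$$
Divide by $j(T+1)n_b$ and let $j\to\infty$. ∎

## V. Concluding Remarks

We have constructed explicit streaming codes for which, under list decoding, a corrupted packet costs asymptotically no more than an erased one. A single code has this property at every delay up to $H$, and its decoder is deterministic and runs in polynomial time.

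The result is asymptotic. We made no attempt to reduce the exponent in the packet size, and the present parameters are far from practical. The main open question is whether list-decoding capacity can be reached at all delays with packets whose size depends only on $\varepsilon$. It would also be interesting to reduce the list size in Theorem 1 to $O(1/\varepsilon)$, and to obtain lists $\mathcal L_t$ of constant average size, as for the random codes of [15].

## Appendix A: Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* Choose a basis $P_1,\ldots,P_r$ of $V$ with distinct degrees, and consider the folded Wronskian
$$\det\big(P_a(\gamma^jX)\big)_{1\le a\le r,\ 0\le j<r}.$$
Its leading coefficient is a nonzero multiple of the Vandermonde determinant in the distinct elements $\gamma^{\deg P_a}$. So it is a nonzero polynomial of degree at most $rmc$.

Suppose that a $d$-dimensional subspace of $V$ has folded value zero at $p$. After a change of basis, $d$ rows of the matrix vanish at each point $\gamma^{pm+j}$ with $0\le j\le m-r$. Each such point is then a root of multiplicity at least $d$. The sum in the lemma is therefore at most $rmc/(m-r+1)\le rc(1+2r/m)$. ∎

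*Proof of Lemma 2.* We use the following theorem of [23]. Given a basis of a space $\mathcal B$ of matrices over a finite field, one can compute in deterministic polynomial time a subspace $\mathcal U$ maximizing $\dim\mathcal U-\dim\mathcal B(\mathcal U)$, where $\mathcal B(\mathcal U)$ is the span of all images.

(Rectangular matrices may be padded with zeros. If the algorithm is run over an extension field, the sum of the Galois conjugates of its output is defined over $\mathbb F$. It is again a maximizer, since the objective is supermodular.)

Let $\mathcal B$ be spanned by the maps $E\otimes g_{a,p}$ from $\bigoplus_a\mathbb F^\alpha\otimes X_a$ to $\bigoplus_pZ_p$, where $E$ ranges over the coordinate functionals of $\mathbb F^\alpha$. For a subspace $\mathcal U$ of the domain, let $U_a$ be the span of all its components in $X_a$. Then
$$\mathcal U\subseteq\bigoplus_a\mathbb F^\alpha\otimes U_a,\qquad \mathcal B(\mathcal U)=\bigoplus_p\sum_ag_{a,p}(U_a).$$
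A maximizer must therefore equal $\bigoplus_a\mathbb F^\alpha\otimes U_a$. On such subspaces the two objectives coincide. ∎

## Appendix B: Proof of Property 2

Let $J\ne J'$ share a position, and let their levels be $h\le h'$. If $h=h'$, their indices differ by one or two, so $|\kappa_J-\kappa_{J'}|\ge2^{-h}$. If $h<h'$, then
$$\kappa_J-\kappa_{J'}\ge3\cdot2^{-h}-5\cdot2^{-h-1}=2^{-h-1}.$$

Prescribing $\omega_J^{(b)}(p)-\omega_{J'}^{(b)}(p)$ confines $b(\kappa_J-\kappa_{J'})\tau(p)$ to an interval of length two. It therefore confines $\tau(p)$ to an interval of length $4|J|/b$. Since $b\le n$, such an interval contains at most
$$2(4n|J|/b+1)\le10n|J|/b$$
positions.

At each level $h'\ge h$, at most one cell shares source positions with $J$, and at most six share channel positions. So there are at most $7K$ choices of $J'$, and at most $r^2$ choices of $(e,e')$. Summing over $J$ with Property 1(d) gives at most
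$$7K\cdot r^2\cdot\frac{10n}{b}\cdot2K\ell=\frac{140K^2r^2n\ell}{b}$$
ties. ∎
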